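\documentclass[12pt]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\proof}{\noindent{\it Proof:\ \ }}
\newcommand{\proofof}[1]{\noindent{\it Proof of #1:\ \ }}
\newcommand{\qed}{\hfill\rule{4pt}{7pt}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hi}{\mathbb{H}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\epsilon}

\begin{document}

\title{Curvature homogeneous metrics\\on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The curvature tensor is the basic local invariant of a Riemannian metric,
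and one would like to know how strongly a manifold is constrained when
this invariant cannot tell its points apart. A metric is {\it curvature
homogeneous} if its curvature tensors at any two points correspond under
a linear isometry of the tangent spaces. In dimension three this just
says that the Ricci eigenvalues are constant. The notion goes back to
I.~Singer \cite{Si}, who asked if it forces local homogeneity.

On open manifolds it does not. K.~Sekigawa and H.~Takagi found complete
examples that depend on arbitrary functions, and many more are now known;
see \cite{BKV,Bro,SW}. Locally, every three dimensional curvature tensor
occurs; see \cite{BKV,KP}. Closed manifolds have appeared to be far more
rigid. A metric with the curvature tensor of an irreducible symmetric
space is locally symmetric \cite{TV}. No new closed examples arise among
simply connected 4-manifolds of cohomogeneity one \cite{VZ}, nor in the
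classification of curvature homogeneous hypersurfaces of space forms,
begun by K.~Tsukada and continued by R.~Bryant, L.~Florit and W.~Ziller
\cite{BFZ}. Both papers point out that the isoparametric hypersurfaces of
\cite{FKM} were the only compact inhomogeneous examples available.
Moreover, M.~Gromov conjectured that, on a closed manifold, the curvature
homogeneous metrics with a given curvature tensor form a finite
dimensional space up to isometry; see \cite{BKV,Bro}.

Our main result is that in dimension three, for metrics with H\"older
continuous curvature, none of this rigidity survives. One single
curvature tensor is carried by all closed orientable 3-manifolds. Denote
by $\Sp^3_t$ the Berger sphere obtained from the unit sphere by
multiplying the length of the Hopf fibers by $t$. Its Ricci eigenvalues
are $4-2t^2$, $4-2t^2$ and $2t^2$.

\begin{theorem}\label{main}
There are $t>2$ and $\alpha>0$ such that every closed orientable
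3-manifold admits a metric of class $C^{2,\alpha}$ whose curvature tensor
is, at every point, that of $\Sp^3_t$. On each such manifold, the
isometry classes of these metrics form a space of infinite dimension.
\end{theorem}

Here dimension means covering dimension for the Lipschitz distance.
Theorem~\ref{main} follows from an analogue of the Nash--Kuiper theorem,
which describes the metrics that can be approximated by curvature
homogeneous ones.

\begin{theorem}\label{approx}
There is $\alpha>0$ with the following property. Let $g_0$ be a smooth
metric of constant scalar curvature $s$ on a closed orientable
3-manifold, such that $s/2$ is not an eigenvalue of $-\Delta_{g_0}$. Let
$\rho_1\le\rho_2\le\rho_3$ be numbers with
\begin{equation}\label{short}
\rho_1+\rho_2+\rho_3=s,\qquad \rho_1\,g_0<\Ric_{g_0}<\rho_3\,g_0 .
\end{equation}
Then $g_0$ is a $C^1$ limit of $C^{2,\alpha}$ metrics with constant Ricci
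eigenvalues $\rho_1,\rho_2,\rho_3$.
\end{theorem}

Condition \eqref{short} is sharp: any smooth metric which is such a limit
has constant scalar curvature and satisfies \eqref{short} with weak
inequalities. The spectral hypothesis is automatic if $s<0$. As a
consequence, the local realization of curvature tensors becomes a global
one.

\begin{corollary}\label{all}
Every three dimensional curvature tensor with positive scalar curvature
is that of a curvature homogeneous $C^{2,\alpha}$ metric on $\Sp^3$.
Every one with negative scalar curvature is realized in the same way on
each closed orientable hyperbolic 3-manifold.
\end{corollary}

For instance, $\Sp^3$ has a metric with the curvature tensor of
$\Sp^2\times\R$ at every point. As for isometric embeddings, the
restriction on the regularity is part of the phenomenon. We will see in
Proposition~\ref{rigid} that Theorem~\ref{main} is false for metrics of
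class $C^3$. We do not determine the best exponent $\alpha$, and we do
not decide Gromov's conjecture for smooth metrics in dimension three.

In high dimensions the conjecture fails for smooth metrics. It does so
even for simply connected manifolds with positive Ricci curvature, and
even if finitely many derivatives of the curvature are also prescribed.

\begin{theorem}\label{smooth}
Let $n\ge2$ and $k\ge0$. For all large $m$, the manifold
$\Sp^n\times\Spin(m+1)$ carries a family of pairwise non-isometric smooth
metrics with positive Ricci curvature, parametrized by the smooth
positive even functions on $[-1,1]$, such that
$(R,\nabla R,\dots,\nabla^kR)$ is the same, up to linear isometry, at all
points of all of them. None of these metrics is locally homogeneous, and
the family can be taken arbitrarily $C^{k+2}$ close to a symmetric
metric.
\end{theorem}

We prove Theorem~\ref{approx} by convex integration, the method of
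J.~Nash, N.~Kuiper and M.~Gromov \cite{Na,Ku,Gr1}. H\"older estimates are
obtained by mollifying between stages, as in \cite{CDS}. The elementary
perturbations are transverse traceless waves of high frequency, familiar
from general relativity \cite{CB}. Their effect on the Ricci tensor
resembles that of the waves used for stationary Euler flows in \cite{CS}.
Three such waves bring the Ricci eigenvalues uniformly close to the
prescribed ones. The difficulty here is topological, since eigenvectors
are singular along the curves where two eigenvalues meet, and no small
change of the Ricci tensor removes these curves. Infinitely many smaller
waves then give an exact solution.

The closest earlier flexibility results for curvature concern
inequalities or the scalar curvature \cite{Lo1,Lo2,ART,Wa}, or give
$C^{1,1}$ metrics whose curvature is prescribed only on an open dense set
\cite{BH}. Theorem~\ref{smooth} is independent of the rest and explicit.
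It was suggested by the weakly isoparametric immersions of \cite{BFZ},
and uses cubature formulas in the way that spherical designs are used in
\cite{Gr2}.

Section~\ref{pre} fixes the notation and explains how to keep the scalar
curvature constant. In Section~\ref{waves} we show how to add a wave to
the Ricci tensor. This is applied in Section~\ref{first} to find
approximate solutions, and in Section~\ref{exact} to prove
Theorem~\ref{approx} and Corollary~\ref{all}. Section~\ref{berger}
contains the proof of Theorem~\ref{main} and the obstruction in class
$C^3$, and Section~\ref{sc} the proof of Theorem~\ref{smooth}.

\section{Preliminaries}\label{pre}

All manifolds are connected. Until the end of Section~\ref{exact} we fix
an oriented $(M,g_0)$, its scalar curvature $s$, and
$\rho=(\rho_1,\rho_2,\rho_3)$ as in Theorem~\ref{approx}. We write
$\|\cdot\|_r$ for the $C^r$ norm in a fixed finite atlas, a H\"older norm
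if $r$ is not an integer. The letter $C$ stands for constants that depend
only on these data. All our metrics will be close to $g_0$ in $C^{3/2}$.

For a metric $g$, let $s_g$ be its scalar curvature and
$\lambda(g)=(\lambda_1\le\lambda_2\le\lambda_3)$ its Ricci eigenvalues.
Recall that the ordered eigenvalues of a symmetric bilinear form with
respect to an inner product are locally Lipschitz functions of the pair.
In coordinates,
\begin{equation}\label{ric}
(\Ric_g)_{ij}=\tfrac12\,g^{kl}\big(\partial_i\partial_kg_{jl}
+\partial_j\partial_kg_{il}-\partial_k\partial_lg_{ij}
-\partial_i\partial_jg_{kl}\big)+Q_{ij}(g^{-1},\partial g),
\end{equation}
where $Q_{ij}$ is a polynomial. Up to a change of $Q_{ij}$, the second
order part is a divergence, and the same holds for $s_g$. Hence $\Ric_g$
and $s_g$ converge as distributions when the metrics converge in $C^1$.
This proves the claim on the sharpness of \eqref{short}.

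In Section~\ref{exact} our objects will depend on a large number $L$. We
call a number, function or tensor $u$ {\it moderate} if
$\|u\|_m\le C_mL^{p_m}$ for every $m$, with $C_m$ and $p_m$ independent
of $L$. By the chain rule, moderation is preserved by sums, products,
derivatives, and composition with a moderate function. It is also
preserved by reciprocals and square roots of functions bounded below by
$L^{-p}/C$. Simple eigenvalues and their eigenlines are moderate if the
endomorphism is, and if the gaps have such a lower bound. In these
statements, and in all similar ones below, the exponents of the result
depend only on the exponents of the data, and not on $M$, $g_0$ or
$\rho$.

\subsection{Correcting the scalar curvature}

Since $s_g$ is weakly continuous, errors in the sum of the Ricci
eigenvalues cannot be removed by our oscillations. We remove them by a
conformal change. This is the only use of the spectral hypothesis.

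\begin{lemma}\label{conf}
There is $\e_0>0$ such that, if $g$ is a smooth metric with
$\|g-g_0\|_{3/2}\le\e_0$ and $\|s_g-s\|_{1/2}\le\eta\le\e_0$, then some
smooth metric $g'=u^4g$ satisfies $s_{g'}=s$ and
$$
\|g'-g\|_{3/2}+\|\Ric_{g'}-\Ric_g\|_0\le C\eta,\qquad
\|g'-g\|_2\le C\eta\,\|g\|_2 .
$$
If $g$ is moderate, then $\|g'\|_3\le CL^p$ for some $p$.
\end{lemma}
\proof
We need a zero with $f=s_g$ of the map
$$
(g,f,u)\mapsto-8\Delta_gu+fu-su^5,
$$
which is smooth from a neighborhood of $(g_0,s,1)$ in
$C^{3/2}\times C^{1/2}\times C^{5/2}$ to $C^{1/2}$. It vanishes at all
points $(g,s,1)$. Its derivative in $u$ at $(g_0,s,1)$ is
$-8\Delta_{g_0}-4s$, which is invertible. The implicit function theorem
gives a solution with $\|u-1\|_{5/2}\le C\eta$, and $u$ is smooth by
elliptic regularity. The first estimates follow, since
$\Ric_{g'}-\Ric_g$ involves two derivatives of $u$ but only one of $g$.

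Differentiating the equation in a chart we get
$g^{ij}\partial_i\partial_j(\partial_ku)=f_k$, where
$\|f_k\|_{1/2}\le CL^p$ if $g$ is moderate. The $g^{ij}$ are uniformly
elliptic and uniformly bounded in $C^{1/2}$, so the Schauder estimate
gives the last claim.
\qed

We take $\e_0$ so small that all $g$ with $\|g-g_0\|_0\le3\e_0$ are
uniformly positive definite.

\section{Waves in the Ricci tensor}\label{waves}

In this section we show that any loop of traceless tensors which vanish
on a line field, and whose average is zero, can be added to the Ricci
tensor. The plane field orthogonal to the line field need not be
integrable.

\medskip

Given a metric and a line $\xi\subset T_xM$, let $P_\xi$ be the plane of
traceless symmetric 2-tensors $z$ with $z(\xi,\cdot)=0$. Unit vectors
$v\in\xi$ and $b\perp\xi$ identify $P_\xi$ with $\C$, by
\begin{equation}\label{ident}
z_1+iz_2\ \longleftrightarrow\
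\begin{pmatrix}z_1&z_2\\ z_2&-z_1\end{pmatrix}
\quad\mbox{in the basis }\{b\times v,\,b\}\mbox{ of }\xi^\perp .
\end{equation}
The eigenvalues of $z$ on $\xi^\perp$ are $\pm|z|$. The identification
does not depend on the sign of $b$, and it is conjugated when $v$ is
replaced by $-v$.

Let $\xi$ be a line field on an open subset of $M$. A {\it wave} along
$\xi$ is a map $\gamma$ that assigns to each vector of $\xi_x$ an element
of $P_{\xi_x}$, such that $\theta\mapsto\gamma(\theta v)$ is
$2\pi$-periodic with mean zero for each unit vector $v\in\xi_x$. We
require $\gamma$ to vanish for $x$ outside a compact subset of the domain
of $\xi$, and extend it by zero. Norms of $\gamma$ are those of
$(x,\theta)\mapsto\gamma(\theta v(x))$, for local unit sections $v$ of
$\xi$.

We begin with the case where $\xi$ is spanned by a gradient.

\begin{lemma}\label{one}
Let $g$ be a smooth metric with $\|g-g_0\|_{3/2}\le2\e_0$, and $\phi$ a
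smooth function on an open set $O$ with $1/2\le|d\phi|\le2$. Let
$W(x,\theta)\in P_{\R\nabla\phi(x)}$ be smooth, compactly supported in
$O$, and $2\pi$-periodic with mean zero in $\theta$. Let $H$ be the
periodic solution with mean zero of $|d\phi|^2\partial_\theta^2H=-2W$,
and set
$$
\tilde g=g+\nu^{-2}H(\cdot,\nu\phi).
$$
There is $K$, bounded by a polynomial in $\|g\|_3$, $\|\phi\|_4$ and
$\|W\|_3$, such that for $\nu\ge K$ we have
$\|\tilde g-g\|_2\le C\|W\|_0+K\nu^{-1}$ and
$$
\|\Ric_{\tilde g}-\Ric_g-W(\cdot,\nu\phi)\|_0
+\|s_{\tilde g}-s_g\|_{1/2}+\|\tilde g-g\|_{3/2}\le K\nu^{-1/2}.
$$
\end{lemma}
\proof
The 2-jet of $\tilde g-g$ is a polynomial in $1/\nu$ whose coefficients
are smooth functions of $(x,\theta)$, evaluated at $\theta=\nu\phi(x)$.
The only term of degree zero is
$\partial_k\phi\,\partial_l\phi\,\partial_\theta^2H_{ij}$, which appears
in $\partial_k\partial_l\tilde g_{ij}$. This gives the estimates for
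$\tilde g-g$. Since $H$ is traceless and $H(\nabla\phi,\cdot)=0$, the
contribution of this term to \eqref{ric} is
$-\frac12|d\phi|^2\partial^2_\theta H=W$, and its contribution to the
scalar curvature is zero.

Therefore both $\Ric_{\tilde g}-\Ric_g-W(\cdot,\nu\phi)$ and
$s_{\tilde g}-s_g$ have the form $\nu^{-1}E(x,\nu\phi(x),1/\nu)$. Here
$E$ is a polynomial in $1/\nu$, $1/\det g$, $1/\det\tilde g$ and the
2-jets of $g$, $\phi$ and $H$. Such an expression is at most $K/\nu$ in
$C^0$ and at most $K$ in $C^1$, and we conclude by interpolation.
\qed

\begin{proposition}\label{wave}
Let $g$ be a smooth metric with $\|g-g_0\|_{3/2}\le\e_0$, let $\gamma$ be
a smooth wave for $g$ along a smooth line field $\xi$, and let
$0<\eta\le\e_0$. Then there are a smooth metric $\tilde g$ and a smooth
section $\psi$ of $\xi$ such that
\begin{equation}\label{w1}
\|\Ric_{\tilde g}-\Ric_g-\gamma(\psi)\|_0
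+\|s_{\tilde g}-s_g\|_{1/2}+\|\tilde g-g\|_{3/2}\le\eta,
\end{equation}
\begin{equation}\label{w2}
\|\tilde g-g\|_2\le C\|\gamma\|_0+\eta .
\end{equation}
If $\xi$ is defined on all of $M$, and $g$, $\xi$, $\gamma$ and $1/\eta$
are moderate, then $\tilde g$ can be taken moderate.
\end{proposition}
\proof
Set $\eta'=\eta/(C'(1+\|\gamma\|_0))$, where $C'$ is a large constant.
For small $\ell>0$ take a maximal $\ell$-separated subset of $(M,g_0)$.
The balls of radius $\ell$ around its points cover $M$. By a volume
count, each of the doubled balls meets fewer than $N=1000$ others. So the
doubled balls split into $N$ families of disjoint balls, with unions
$O_1,\dots,O_N$. Choose $\chi_j\colon M\to[0,1]$ with compact support in
$O_j$, equal to $1$ on the corresponding balls of radius $\ell$, and with
$\|\chi_j\|_m\le C_m\ell^{-m}$. At each point some $\chi_j$ equals $1$.

The doubled balls over which $\gamma$ vanishes play no role, and the
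others lie in the domain of $\xi$ if $\ell$ is small. On each of these in
$O_j$, let $v_j$ be a unit section of $\xi$. Let $\phi_j$ be the linear
function in $g_0$-normal coordinates whose $g$-gradient at the center is
$v_j$. We fix $\ell$ so small that $|\nabla\phi_j-v_j|\le\eta'$ on all
these balls.

For $T>0$ define
$$
Z(x,\theta_1,\dots,\theta_N)
=\gamma\Big(T\sum_j\chi_j(x)\sin\theta_j\ v_j(x)\Big),
$$
and let $Z_j(x,\theta_1,\dots,\theta_j)$ be the average of $Z$ over
$\theta_{j+1},\dots,\theta_N$. The mean of $e^{iy\sin\theta}$ is the
Bessel function $J_0(y)$, which is even and satisfies
$|J_0(y)|\le\min\{1,|y|^{-1/2}\}$. In terms of the Fourier coefficients
$\hat\gamma_m(x)$ of the loop at $x$ we thus get
$$
|Z_0|=\Big|\sum_{m\ne0}\hat\gamma_m\prod_jJ_0(mT\chi_j)\Big|
\le T^{-1/2}\sum_{m\neq0}|\hat\gamma_m|\le CT^{-1/2}\|\gamma\|_2 .
$$
Fix $T$ so that $|Z_0|\le\eta'$.

We now construct metrics $g^{(0)}=g,g^{(1)},\dots,g^{(N)}$ and
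frequencies $\nu_1,\dots,\nu_N$ by induction. Given $g^{(j-1)}$ and
$\nu_1,\dots,\nu_{j-1}$, put
$$
W_j(x,\theta)=(Z_j-Z_{j-1})
\big(x,\nu_1\phi_1(x),\dots,\nu_{j-1}\phi_{j-1}(x),\theta\big).
$$
This is well defined and smooth on $M\times\R$, because $Z$ does not
depend on $\theta_i$ where $\chi_i=0$. It is compactly supported in
$O_j$, has mean zero in $\theta$, takes values in $P_\xi$, and
$\|W_j\|_0\le C\|\gamma\|_0$. Let $\widehat W_j$ be its orthogonal
projection to $P_{\R\nabla\phi_j}$, where the gradient, the plane and the
projection are those of $g^{(j-1)}$. Then
$$
\|\widehat W_j-W_j\|_0\le C\|\gamma\|_0
\big(\eta'+\|g^{(j-1)}-g\|_0\big).
$$
Let $g^{(j)}$ be given by Lemma~\ref{one} applied to $g^{(j-1)}$,
$\phi_j$ and $\widehat W_j$, with $\nu_j\ge K$ so large that
$K\nu_j^{-1/2}\le\eta'$.

Set $\tilde g=g^{(N)}$ and $\psi=T\sum_j\chi_j\sin(\nu_j\phi_j)\,v_j$.
Since
$$
\sum_jW_j(\cdot,\nu_j\phi_j)=\gamma(\psi)-Z_0,
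$$
adding the $N$ estimates from Lemma~\ref{one} gives \eqref{w1} and
\eqref{w2}, provided $C'$ is large. If the data are moderate, each of
$1/\ell,T,\nu_1,\dots,\nu_N$ can in turn be chosen of the form $CL^p$. As
$N$ is fixed, $\tilde g$ is then moderate.
\qed

\begin{remark}\label{cont}
{\rm Suppose that $\xi$ and $\gamma$ are only continuous, that $\gamma$
is a wave for $g_0$ with $\|\gamma\|_0\le C$, and that
$\|g-g_0\|_0\le C\eta$. Smoothing $\xi$ and $\gamma$, projecting, and
subtracting the mean, we get a smooth wave for $g$ within $C\eta$ of
$\gamma$. So \eqref{w1} still holds, with $C\eta$ in place of $\eta$ and
a continuous section $\psi$.}
\end{remark}

\section{Approximate solutions}\label{first}

Here we make the Ricci eigenvalues distinct and almost constant.

\medskip

Let $\kappa=\frac12\min\{s/3-\rho_1,\ \rho_3-s/3\}$, which is positive by
\eqref{short}. For $0<\delta<1$ set
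$$
\rho^\delta=(1-\delta)\,\rho
+\delta\,(s/3-\kappa,\ s/3,\ s/3+\kappa).
$$
The entries of $\rho^\delta$ add up to $s$, and for
$\delta'\le\delta/2$ we have
\begin{equation}\label{gaps}
\rho^\delta_{i+1}-\rho^\delta_i\ge\kappa\delta,\qquad
\rho^\delta_1-\rho^{\delta'}_1\ge\kappa\delta/2,\qquad
\rho^{\delta'}_3-\rho^\delta_3\ge\kappa\delta/2 .
\end{equation}
A smooth metric $g$ will be called a {\it $\delta$-solution} if $s_g=s$
and $|\lambda_i(g)-\rho_i^\delta|\le\kappa\delta/10$ everywhere, for
$i=1,2,3$.

\begin{proposition}\label{start}
For every sufficiently small $\delta>0$, there are $\delta$-solutions
arbitrarily close to $g_0$ in $C^{3/2}$.
\end{proposition}
\proof
Write $c=\rho^\delta$, with $\delta$ so small that
$c_1<\Ric_{g_0}<c_3$. In this proof symmetric tensors are seen as
endomorphisms by means of $g_0$. Let $\eta>0$ be small. We add three
waves.

\medskip

{\it The first wave.} Since $M$ is parallelizable, it has global
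orthonormal vector fields $v_0$ and $b_0$, which identify $P_{\R v_0}$
with $\C$. At each point $x$ the set
$$
\{z\in P_{\R v_0}:\ c_1\le\Ric_{g_0}+z\le c_3\}
$$
is compact and convex, with $0$ in its interior. Its boundary is a curve
$\varrho(x,\vartheta)e^{i\vartheta}$, with $\varrho$ positive and
continuous. Reparametrize this curve by $\theta\in[0,2\pi]$, starting at
$\vartheta=0$, so that $d\theta$ is proportional to $d\vartheta/\varrho$.
Its mean is then a multiple of $\int e^{i\vartheta}d\vartheta=0$, and we
have a continuous wave $\gamma$ along $\R v_0$. Remark~\ref{cont} gives a
metric whose Ricci tensor is within $C\eta$ of the continuous field
$A=\Ric_{g_0}+\gamma(\psi)$.

The eigenvalues $a_1\le a_2\le a_3$ of $A$ lie in $[c_1,c_3]$ and add up
to $s$. At each point, either $a_1=c_1$ or $a_3=c_3$. It follows that
$$
a_1=c_1\ \mbox{ on }\ M_+=\{a_2\ge c_2\},\qquad
a_3=c_3\ \mbox{ on }\ M_-=\{a_2\le c_2\}.
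$$
Moreover $Av_0=\Ric_{g_0}v_0$, and hence
\begin{equation}\label{key}
\la(A-c_1)v_0,(c_3-A)v_0\ra
=\la(\Ric_{g_0}-c_1)(c_3-\Ric_{g_0})v_0,v_0\ra>0 .
\end{equation}
Thus $v_0$ never lies in $\ker(A-c_1)\oplus\ker(A-c_3)$. This is what
will allow us to separate the double eigenvalues of $A$.

\medskip

{\it The second wave.} On $M_+$ the eigenvalue $c_1$ is simple, so
$\xi=\ker(A-c_1)$ is a continuous line field. Setting $r=(c_3-c_2)/2$, we
have
$$
A|_{\xi^\perp}=\tfrac12(c_2+c_3)\,I+r\,w,\qquad w\in P_\xi,\quad|w|\le1,
$$
and $|w|<1$ exactly on the open set $\{a_2>c_2\}$. By \eqref{key}, the
projection of $v_0$ to $\xi^\perp$ does not vanish. Use its direction as
the vector $b$ in \eqref{ident}. Then $w$ becomes a complex number,
defined up to conjugation. If $w=-1$, then $Ab=c_3b$, which contradicts
\eqref{key}. So the values of $w$ form a compact subset ${\cal K}$ of the
closed unit disk with $-1\notin{\cal K}$.

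For $|w|<1$, let $m_w$ be the conformal automorphism of the disk with
$m_w(0)=w$ and $m_w(-1)=-1$. Write
$m_w(e^{i\vartheta})=e^{iq_w(\vartheta)}$, where $q_w$ is an increasing
homeomorphism of $[-\pi,\pi]$. Let $\beta\colon[0,1]\to[0,1]$ be
continuous, equal to $1$ on $[0,1-2\e]$ and to $0$ on $[1-\e,1]$. If $\e$
is small, then $\arg w\in(-\pi,\pi)$ is continuous on
$\{w\in{\cal K}:|w|\ge1-2\e\}$, and stays away from $\pm\pi$ by an amount
independent of $\e$. For $w\in{\cal K}$ consider the loop in the unit
circle
$$
\Gamma_w(\theta)=\exp\, i\Big(\beta(|w|)\,q_w\big(2\arcsin(\sin\theta)\big)
+\big(1-\beta(|w|)\big)\arg w\Big),
$$
and call its mean $\mu_w$. It is continuous in $(w,\theta)$, and
$\Gamma_{\bar w}(-\theta)=\overline{\Gamma_w(\theta)}$.

Notice that $2\arcsin(\sin\theta)$ is uniformly distributed in
$[-\pi,\pi]$. So if $|w|\le1-2\e$, the mean value property gives
$\mu_w=m_w(0)=w$. If $1-2\e<|w|<1$, the mean of $|m_w-w|^2$ on the unit
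circle is $1-|w|^2\le4\e$. Hence $q_w-\arg w$ tends to zero in measure as
$\e\to0$, uniformly for such $w\in{\cal K}$. We can therefore fix $\e$ so
that $|\mu_w-w|\le\eta$ on all of ${\cal K}$.

For a unit vector $v\in\xi$ define
$\gamma_+(\theta v)=r\,(\Gamma_w(\theta)-\mu_w)$. The symmetry of
$\Gamma_w$ makes this consistent with the change of $v$ to $-v$. Since
$\Gamma_w$ is constant for $|w|\ge1-\e$, we get a continuous wave with
compact support in $\{a_2>c_2\}$. At each point of $M_+$ and for each
$\theta$, the eigenvalues of $A+\gamma_+(\theta v)$ are
$$
c_1\quad\mbox{and}\quad
\tfrac12(c_2+c_3)\pm r\,|\Gamma_w(\theta)+w-\mu_w| ,
$$
which are within $r\eta$ of $c_1,c_2,c_3$.

\medskip

{\it The third wave.} The same argument, applied to $-A$ and
$(-c_3,-c_2,-c_1)$, gives a wave $\gamma_-$ with compact support in
$\{a_2<c_2\}$ and with the same property on $M_-$.

\medskip

Add $\gamma_+$ and then $\gamma_-$ by Remark~\ref{cont}. Since
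$M=M_+\cup M_-$ and $\gamma_\pm$ vanishes on $M_\mp$, we obtain a smooth
metric $g$ with
$$
\|\lambda(g)-c\|_0+\|s_g-s\|_{1/2}+\|g-g_0\|_{3/2}\le C\eta .
$$
By Lemma~\ref{conf} we can assume in addition that $s_g=s$. For small
$\eta$ this is a $\delta$-solution.
\qed

\section{Exact solutions}\label{exact}

Once the eigenvalues are distinct, an error of size $\delta$ can be
corrected by waves of amplitude $\sqrt\delta$. This makes the second
derivatives of the metrics converge.

\begin{proposition}\label{stage}
There are an absolute constant $q\ge2$ and a number $\delta_0>0$ with the
following property. Let $g$ be a $\delta$-solution with
$\delta\le\delta_0$ and $\|g-g_0\|_{3/2}\le\e_0/2$, and let
$L\ge\max\{2/\delta,\|g\|_3\}$. Then there is a $(1/L)$-solution $g'$
with
$$
\|g'-g\|_2\le C\sqrt\delta,\qquad\|g'\|_3\le L^q .
$$
\end{proposition}
\proof
Put $\delta'=1/L$ and $\eta=L^{-3}$. Taking $\delta_0$ small, any error
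of size $C\eta$ is negligible compared with $\kappa\delta'$ and $\e_0$.

Mollify $g$ at scale $L^{-10}$, using the atlas and a partition of unity.
The result is a moderate metric $\bar g$ with
$\|\bar g-g\|_{5/2}\le CL^{-5}\|g\|_3\le CL^{-4}$. Since the curvature is
affine in the second derivatives of the metric,
$$
\|\Ric_{\bar g}-\Ric_g\|_0+\|s_{\bar g}-s\|_{1/2}
\le CL\,\|\bar g-g\|_{5/2}\le C\eta .
$$
By \eqref{gaps}, the gaps between the Ricci eigenvalues of $\bar g$ are
at least $\kappa\delta/2$.

Next we explain how to spread two consecutive eigenvalues. Consider a
moderate metric whose Ricci eigenvalues are bounded by $C$ and have gaps
at least $\kappa\delta/2$. Take $i\in\{1,2\}$ and a moderate function $d$
with $\kappa\delta/4\le d\le C\delta$. Let $\xi$ be the eigenline of the
eigenvalue different from $\lambda_i$ and $\lambda_{i+1}$, and use a unit
eigenvector of $\lambda_i$ as the vector $b$ in \eqref{ident}. The
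component of the Ricci tensor in $P_\xi$ is then the real number
$a=(\lambda_{i+1}-\lambda_i)/2$. Put $r=a+d$ and use the loop of
\cite{CDS},
$$
\gamma(\theta v)=r\,e^{\sqrt{-1}\,y\sin\theta}-a,
\qquad\mbox{where}\quad J_0(y)=a/r,\quad0<y<j_0,
$$
and $j_0$ is the first positive zero of $J_0$. This is a wave along
$\xi$. We have $1-J_0(y)=F(y^2)$ for a diffeomorphism
$F\colon[0,j_0^2]\to[0,1]$, so that $y^2=F^{-1}(d/r)$. It follows that
$\gamma$ is moderate, and that
$$
|\gamma|\le ry+d\le C\sqrt{rd}\le C\sqrt\delta .
$$
Since $|a+\gamma|=a+d$, Proposition~\ref{wave} gives a moderate metric
whose Ricci eigenvalues are, up to $C\eta$, obtained by replacing
$\lambda_i,\lambda_{i+1}$ with $\lambda_i-d,\lambda_{i+1}+d$. The metric
has changed by at most $C\sqrt\delta$ in $C^2$ and $\eta$ in $C^{3/2}$,
and its scalar curvature by at most $\eta$ in $C^{1/2}$.

Assume that $\rho_2<\rho_3$. Apply this construction to $\bar g$ with
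$i=1$ and $d=\lambda_1-\rho_1^{\delta'}$, which is allowed by
\eqref{gaps}. The lower gap increases, and the upper one is still at
least $\rho_3-\rho_2-C\delta$. So we can apply it to the resulting
metric, now with $i=2$ and $d=\rho_3^{\delta'}-\lambda_3$. If instead
$\rho_2=\rho_3$, then $\rho_1<\rho_2$ and we do the two operations in the
opposite order.

In both cases we get a moderate metric $\tilde g$ with
$\|\tilde g-g\|_2\le C\sqrt\delta$ and
$\|\tilde g-g\|_{3/2}+\|s_{\tilde g}-s\|_{1/2}\le C\eta$. Two of its
Ricci eigenvalues are within $C\eta$ of $\rho_1^{\delta'}$ and
$\rho_3^{\delta'}$. Taking the trace, the remaining one is within $C\eta$
of $\rho_2^{\delta'}$. Lemma~\ref{conf} turns $\tilde g$ into a
$\delta'$-solution $g'$ with
$\|g'-\tilde g\|_2\le CL\eta\le C\sqrt\delta$ and $\|g'\|_3\le CL^p$,
where $p\ge1$ is an absolute constant. Take $q=p+1$.
\qed

\proofof{Theorem~\ref{approx}}
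Let $0<\e\le\e_0/2$. For a small $\delta_1\le\delta_0$,
Proposition~\ref{start} gives a $\delta_1$-solution $g_1$ with
$\|g_1-g_0\|_{3/2}\le\e/2$. Choose $L_1\ge\max\{2/\delta_1,\|g_1\|_3\}$
and set
$$
\delta_{k+1}=1/L_k,\qquad L_{k+1}=L_k^q .
$$
Then $L_k\ge2/\delta_k$ for all $k$. Proposition~\ref{stage} inductively
produces $\delta_k$-solutions $g_k$ with $\|g_k\|_3\le L_k$ and
$\|g_{k+1}-g_k\|_2\le C\sqrt{\delta_k}$. Indeed,
$\delta_{k+1}\le\delta_k/2$, so these increments add up to at most
$C\sqrt{\delta_1}$. Hence $\|g_k-g_0\|_{3/2}\le\e$ for all $k$ if
$\delta_1$ was small enough.

For $k\ge2$ we have $\|g_{k+1}-g_k\|_3\le2L_{k+1}=2\delta_k^{-q^2}$. By
interpolation,
$$
\|g_{k+1}-g_k\|_{2+\alpha}\le C\,\delta_k^{(1-\alpha)/2-\alpha q^2},
$$
and the exponent is positive for $\alpha=1/(4q^2)$. So $g_k$ converges in
$C^{2,\alpha}$ to a metric within $\e$ of $g_0$ in $C^{3/2}$. Its Ricci
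eigenvalues are $\lim\rho^{\delta_k}=\rho$ at every point.
\qed

\begin{remark}\label{par}
{\rm The construction works with parameters. Take a compact family of
metrics near $g_0$, continuous in the $C^\infty$ topology, all with
scalar curvature $s$ and satisfying \eqref{short}. By compactness, the
same numerical parameters, balls and cutoff functions serve for the whole
family. The fields $v_0,b_0$ are obtained by the Gram--Schmidt process,
and the smoothing in Remark~\ref{cont} can be done for all parameters at
once. The only other choices are the signs of the $v_j$ in
Proposition~\ref{wave}. These do not affect $\tilde g$, since $\phi_j$
changes sign together with $v_j$. So each $g_k$ depends continuously on
the parameters, and the convergence in $C^{2,\alpha}$ is uniform. The
given family is therefore uniformly $C^1$ approximated by continuous
families of $C^{2,\alpha}$ metrics with Ricci eigenvalues $\rho$.}
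\end{remark}

\proofof{Corollary~\ref{all}}
Let $\rho$ be the Ricci eigenvalues of the tensor, and $s$ their sum. If
they coincide we use a metric of constant curvature. Otherwise
$\rho_1<s/3<\rho_3$. For $s<0$, apply Theorem~\ref{approx} to a multiple
of the hyperbolic metric. For $s>0$, apply it to a multiple of $\Sp^3_t$
with $t\ne1$ close to $1$. This is possible because half the scalar
curvature of $\Sp^3_t$ is $4-t^2$, while the only eigenvalue of $-\Delta$
near $3$ is that of the linear functions, $2+t^{-2}>4-t^2$.
\qed

\section{The Berger sphere case}\label{berger}

To use the same curvature tensor on all manifolds we need a uniform bound
for the initial metric. We get it by inserting many copies of one fixed
ball, an idea taken from \cite{Lo1}.

\begin{lemma}\label{unif}
There is $\Lambda>0$ such that every closed 3-manifold has a smooth
metric with scalar curvature $-1$ and Ricci eigenvalues in
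$[-\Lambda,\Lambda]$.
\end{lemma}
\proof
Write ${\cal L}_g=-8\Delta_g+s_g$. Let $g_*$ be a left invariant metric
on the Heisenberg group, identified with $\R^3$. Its scalar curvature is
a negative constant. The bottom of the spectrum of $-\Delta_{g_*}$ is
zero, since its volume growth is polynomial. So, after a dilation of the
coordinates, the first Dirichlet eigenvalue of ${\cal L}_{g_*}$ on the
unit coordinate ball is a negative number $-\mu$. Let $\varphi>0$ be the
corresponding eigenfunction.

Multiply any metric on $M$ by a constant so large that it is almost
Euclidean, together with several derivatives, in normal coordinates on
every ball of radius $10$. Choose a maximal $4$-separated set $\{p_i\}$,
and denote by $B_i(r)$ the coordinate balls around its points. The
$B_i(2)$ are disjoint and the $B_i(4)$ cover $M$. With a fixed cutoff
function, change the metric inside each $B_i(2)$ so that it equals $g_*$
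on $B_i(1)$. In the charts $B_i(5)$, the new metric $g$ and its inverse
have $C^3$ bounds that do not depend on $M$.

Since ${\cal L}_g$ has a negative eigenvalue, the negative case of the
Yamabe problem gives $u>0$ with ${\cal L}_gu=-u^5$. That is, $u^4g$ has
scalar curvature $-1$. The maximum principle gives $u^4\le\max(-s_g)$. On
the other hand, by Green's formula on $B_i(1)$,
$$
\int\varphi\,u^5=-\int\varphi\,{\cal L}_gu
\ge-\int u\,{\cal L}_g\varphi=\mu\int\varphi\,u .
$$
So $u^4\ge\mu$ somewhere in each $B_i(1)$. The Harnack inequality and the
interior elliptic estimates now bound $\log u$ in $C^2(B_i(4))$,
independently of $M$ and $i$. This bounds the curvature of $u^4g$.
\qed

\proofof{Theorem~\ref{main}}
For $t>2$, the multiple of $\Sp^3_t$ with scalar curvature $-1$ has Ricci
eigenvalues
$$
\rho=\frac{1}{2t^2-8}\,(4-2t^2,\ 4-2t^2,\ 2t^2).
$$
Fix $t$ so close to $2$ that $\rho_1<-\Lambda$ and $\rho_3>\Lambda$. The
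existence follows by applying Theorem~\ref{approx} to the metric $g_0$ of
Lemma~\ref{unif} and rescaling.

For the second claim let $G$ be the isometry group of $g_0$. The
traceless divergence free symmetric tensors form an infinite dimensional
space \cite{BEM}. Since $G$ is compact, this space has $G$-invariant
subspaces $V$ of arbitrarily large finite dimension. For small $h\in V$,
let $g_h$ be the unique metric conformal to $g_0+h$ with scalar curvature
$-1$. The map $h\mapsto g_h$ is smooth and $G$-equivariant, and its
differential at $0$ has the form $h\mapsto h+f_hg_0$. This tensor is a
Lie derivative of $g_0$ only if $h=0$, since $h$ is $L^2$-orthogonal to
$f_hg_0$ and to all Lie derivatives of $g_0$. By Ebin's slice theorem
\cite{Eb}, for small $h$ and $h'$ the metrics $g_h$ and $g_{h'}$ are
isometric only if $h'\in G\cdot h$.

Therefore, for every $m$ there is an $m$-dimensional cube of pairwise
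non-isometric metrics to which Remark~\ref{par} applies. In the space of
isometry classes, the images of opposite faces are at positive Lipschitz
distance. The same then holds for a sufficiently close family of metrics
with Ricci eigenvalues $\rho$. Let $X$ be the image of this second
family. If $\dim X<m$, then $X$ has arbitrarily fine open covers of
multiplicity at most $m$. These pull back to covers of the cube in which
no member meets two opposite faces, contradicting Lebesgue's covering
theorem.
\qed

We now show that one more derivative restores a topological obstruction.

\begin{proposition}\label{rigid}
A closed hyperbolic 3-manifold has no $C^3$ metric whose curvature tensor
is everywhere that of a fixed Berger sphere $\Sp^3_t$, $t\ne1$.
\end{proposition}
\proof
Suppose that it has one. After passing to a double cover, the eigenline
of $2t^2$ is spanned by a $C^1$ unit vector field $e$. The contracted
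Bianchi identity says that $e\otimes e$ is divergence free, and so
$\nabla_ee=0$. If $\Phi_u$ is the flow of $e$, each
$J(u)=d\Phi_u(X)$ is then a Jacobi field, with
$J'(0)=\nabla_Xe\perp e$. Its tangential part is constant, and its normal
part solves $J''+t^2J=0$. Hence the maps $\Phi_u$, $u\in\R$, are
uniformly Lipschitz.

Lift the flow to $\Hi^3$, with the hyperbolic distance $d$. It commutes
with the deck group, and all $\Phi_u$ are $K$-Lipschitz for some $K$.
Take a finite set of generators $\sigma_i$ of the deck group. Since they
have no common fixed point at infinity, the function
$\omega(x)=\max_id(x,\sigma_ix)$ is proper. Moreover
$\omega(\Phi_ux)\le K\omega(x)$. Applying this on a compact fundamental
domain, we find $D$ such that $d(x,\Phi_ux)\le D$ for all $x$ and $u$.

Let $F_T(x)$ be the center of mass of the arc $\Phi_ux$, $0\le u\le T$,
for the measure $du/T$. In $\Hi^3$ the center of mass is $1$-Lipschitz
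for the $L^1$ transport distance \cite{St}. So $F_T$ is $K$-Lipschitz,
and $d(F_T(\Phi_ux),F_T(x))\le|u|D/T$ for small $u$. Its Jacobian is
thus $O(1/T)$ almost everywhere. Being equivariant, $F_T$ descends to a
map of the closed manifold that is homotopic to the identity, and hence
onto. For large $T$ this contradicts the area formula.
\qed

\section{Smooth simply connected examples}\label{sc}

In this last section we prove Theorem~\ref{smooth}. We first construct
immersions of $\Sp^n$ that depend on an arbitrary function, and whose
jets of a given order are all congruent. We then use their differentials
as connection forms.

\medskip

Set $r=k+3$. Given a smooth function $\tau$ on $[-1,1]$, extended
smoothly to $\R$, let $c_\tau\colon\R\to\R^{r+1}$ be the unit speed curve
with Frenet curvatures $1,\dots,1,\tau$ and standard initial conditions.
Call $T_1,\dots,T_{r+1}$ its Frenet frame. By the Frenet equations, the
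components of $c_\tau',\dots,c_\tau^{(r+1)}$ in this frame are constants
independent of $\tau$, with the single exception
\begin{equation}\label{tors}
\la c_\tau^{(r+1)},T_{r+1}\ra=\tau .
\end{equation}
By Carath\'eodory's theorem there are $v_1,\dots,v_p\in\Sp^n$ and weights
$w_1,\dots,w_p>0$ such that $\sum w_jP(v_j)=\int_{\Sp^n}P$ for all
polynomials $P$ of degree at most $2r+2$. For $m\ge p(r+1)$ define
$f_\tau\colon\R^{n+1}\to\R^m$ by
$$
f_\tau(x)=\big(\sqrt{w_1}\,c_\tau(\la x,v_1\ra),\
\sqrt{w_2}\,c_0(\la x,v_2\ra),\dots,
\sqrt{w_p}\,c_0(\la x,v_p\ra),\ 0\big).
$$
There are constants $a_{ij}$ such that
\begin{equation}\label{gram}
\la\partial_X^if_\tau,\partial_Y^jf_\tau\ra
=a_{ij}\int_{\Sp^n}\la X,v\ra^i\la Y,v\ra^j\,dv,\qquad1\le i,j\le r .
\end{equation}
For $\tau=0$ this holds for $i,j\le r+1$ as well. The right hand side is
invariant under $O(n+1)$, and depends neither on the point nor on $\tau$.
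Systems of vectors with the same inner products differ by an orthogonal
map. So given $\tau$, $\tau'$, $x\in\Sp^n$ and $A\in O(n+1)$, there is
$B\in O(m)$ such that
\begin{equation}\label{jet}
d(f_{\tau'}\circ A)\ \mbox{ and }\ B\,df_\tau\ \mbox{ agree to order }
k+2\mbox{ at }x .
\end{equation}
From now on we restrict $f_\tau$ to the unit sphere $\Sp^n$.

Let $G=\Spin(m+1)$, with Lie algebra
$\mathfrak g=\Lambda^2(\R e_0\oplus\R^m)$ and left invariant
Maurer--Cartan form $\omega$. Fix a bi-invariant metric on $G$, so small
that the first nonzero eigenvalue of its Laplacian is larger than $n$.
For a fixed $\e>0$, consider on $\Sp^n\times G$ the metrics
$$
g_\tau=g_{\Sp^n}+|\,\omega+\e\,e_0\wedge df_\tau|^2 .
$$

\proofof{Theorem~\ref{smooth}}
The map $B$ in \eqref{jet} induces an isometric automorphism $\sigma$ of
$G$ with $\sigma_*(e_0\wedge y)=e_0\wedge By$. For $b_0\in G$, the
diffeomorphism $(y,b)\mapsto(Ay,b_0\sigma(b))$ pulls $g_{\tau'}$ back to
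$$
g_{\Sp^n}+|\,\omega+\e\,e_0\wedge B^{-1}d(f_{\tau'}\circ A)|^2 .
$$
This agrees with $g_\tau$ to order $k+2$ along $\{x\}\times G$. Since
$x$, $A$ and $b_0$ are arbitrary, $(R,\dots,\nabla^kR)$ is the same at
all points of all the $g_\tau$. The derivatives of $f_\tau$ up to order
$r$ are bounded independently of $\tau$. So as $\e\to0$ the $g_\tau$
converge to the product metric in $C^{k+2}$, uniformly in $\tau$. In
particular, they all have positive Ricci curvature for small $\e$.

It remains to recover $\tau$ from the metric. The projection to $\Sp^n$
is a Riemannian submersion. The horizontal lift of a vector field $X$ is
$\hat X=X-\e\,e_0\wedge df_\tau(X)$, where elements of $\mathfrak g$ are
seen as left invariant fields. These are Killing fields of $G$, so the
fibers are totally geodesic. Hence the Laplacian preserves the functions
that come from $\Sp^n$. It also preserves their orthogonal complement,
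the functions with mean zero on each fiber, and there all its eigenvalues
are larger than $n$. So the eigenspace of $n$ consists of the linear
functions on $\Sp^n$. We conclude that any isometry from $g_\tau$ to
$g_{\tau'}$ covers some $A\in O(n+1)$, and thus sends horizontal lifts to
horizontal lifts.

Up to a nonzero constant, the vertical part of $[\hat X,\hat Y]$ is
$$
F_\tau(X,Y)=df_\tau(X)\wedge df_\tau(Y).
$$
The bracket of $\hat X$ with the vertical field given by
$V\colon\Sp^n\to\mathfrak g$ is
$$
D_XV=X(V)-\e\,[e_0\wedge df_\tau(X),V].
$$
Couple $D$ with the Levi-Civita connection of $\Sp^n$, and define the
function $I_\tau=|D^rF_\tau|^2$ on $\Sp^n$. An isometry as above gives
$I_{\tau'}\circ A=I_\tau$.

The value of $I_\tau$ at a point depends only on the derivatives of
$f_\tau$ of orders $1$ to $r+1$, and is unchanged if these are moved by
$O(m)$. So $I_0$ is constant by \eqref{gram}. Now put
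$\ell(x)=\la x,v_1\ra$, and match the Frenet frames of $c_\tau$ and $c_0$
at $\ell(x)$ by an orthogonal map. By \eqref{tors}, these derivatives of
$f_\tau$ and $f_0$ at $x$ then differ only in the top order, by
$\sqrt{w_1}\,\tau(\ell)\,d\ell^{\,r+1}\otimes T_{r+1}$. Therefore
$$
D^rF_\tau-D^rF_0=\sqrt{w_1}\,\tau(\ell)\ d\ell^{\,r}\otimes
\big(T_{r+1}\wedge(d\ell\wedge df_0)\big)\quad\mbox{at }x .
$$
This term is orthogonal to $D^rF_0$, because $T_{r+1}$ is orthogonal to
$e_0$ and to all derivatives of $f_0$. Since $df_0$ is a homothety,
$n\ge2$ and $|d\ell|^2=1-\ell^2$, we obtain
$$
I_\tau=I_0+a\,\tau(\ell)^2\,(1-\ell^2)^{r+1}
$$
for a constant $a>0$.

Let $\tau$ and $\tau'$ be positive and even. Comparing the zeros of
$I_\tau-I_0$ and $I_{\tau'}-I_0$ we get $Av_1=\pm v_1$, and then
$\tau=\tau'$ on $[-1,1]$. So the metrics are pairwise non-isometric. The
case $\tau'=\tau$ shows that $g_\tau$ is not homogeneous. Being complete
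and simply connected, it is not locally homogeneous either \cite{Si}.
\qed

\end{document}
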